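# Strong uniqueness for stochastic Navier–Stokes equations with nonregular drift, and its failure for weak dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to one borderline exponent, when Veretennikov's theorem extends to incompressible fluids on $\mathbb T^d$ with dissipation $(-\Delta)^\theta$, $0\le\theta\le1$, and nondegenerate additive noise. If $\theta>(d+2)/6$, pathwise uniqueness holds up to explosion for every bounded Borel drift in the range of the noise and every initial condition. This includes the Navier–Stokes equations in dimensions two and three. If $\theta<(d+2)/6$, we construct a bounded Hölder drift in the range of the noise for which there is no strong solution, from any sufficiently regular initial condition and on any time interval. This includes the Euler equations in all dimensions and the Navier–Stokes equations for $d\ge5$. The first statement follows from an abstract theorem, which also applies to reaction–diffusion equations.

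## 1. Introduction

Let $H$ be a separable Hilbert space with norm $|\cdot|$, and let $W$ be a cylindrical Brownian motion in $H$. We study
$$dX_t=\big(AX_t+F(X_t)+B(t,X_t)\big)dt+dW_t,\qquad X_0=x\in E,\quad t\in[0,1],\tag{1.1}$$
under the following hypotheses.

**(H1)** $A$ is self-adjoint and is diagonal in an orthonormal basis, with eigenvalues $-\lambda_k$ and $\inf\lambda_k>0$. For $r\in\mathbb R$, $H_r$ is the Hilbert space with norm $|x|_r=|(-A)^rx|$.

**(H2)** $E$ is a separable Banach space whose norm is $C^1$ away from $0$, and $H_a\subset E\subset H_{-r}$ continuously for some $0\le a<\frac12$ and $r\ge0$. The semigroup $e^{tA}$ is strongly continuous on $E$, and $\int_0^te^{(t-q)A}dW_q$ has continuous paths in $E$.

**(H3)** For some $0\le\beta<1-a$, the map $F:E\to H_{-\beta}$ is $C^1$, with $DF$ bounded on bounded sets.

**(H4)** $B:[0,1]\times E\to H$ is Borel and bounded on bounded sets.

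**Definition 1.1.** A *solution*, on a filtered probability space carrying $W$, consists of a stopping time $0<\zeta\le1$ and an adapted process $X$ which is continuous in $E$ and satisfies the mild form of (1.1) on $[0,\zeta]$. It is *strong* if the filtration can be taken to be the normal filtration of $W$.

**Theorem 1.2.** *Assume* (H1)–(H4) *and let $x\in E$. Any two solutions on the same filtered space, with the same $W$, coincide as long as both are defined. For every $R>|x|_E$ there is a strong solution that lives until time $1$ or until its $E$-norm reaches $R$.*

The equations we have in mind are those of fluid dynamics. Let $d\ge2$, and let $\mathbb H^r$ be the space of divergence-free vector fields on $\mathbb T^d$, constants included, with norm $\|u\|_r^2=\sum_k\langle k\rangle^{2r}|\hat u(k)|^2$. Write $\mathbb H^{r,4}$ for its analogue based on $L^4$, and $\Pi$ for the Leray projection. Put $\Lambda=(-\Delta)^\theta$ for $0<\theta\le1$, and $\Lambda=0$ for $\theta=0$. Consider
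$$du+\big(\Lambda u+\Pi(u\cdot\nabla u)\big)dt=B(t,u)\,dt+dW_t,\qquad W\text{ cylindrical in }H=\mathbb H^s.\tag{1.2}$$
Our main result is the following dichotomy.

**Theorem 1.3.** (i) *Let $\theta>(d+2)/6$, $s>d+2$ and $s+1-2\theta<\alpha<s+\theta-d/2$. Then the conclusion of Theorem 1.2 holds for* (1.2) *with $E=\mathbb H^\alpha$, for every $B$ satisfying* (H4) *and every $u_0\in E$. For $\theta=1$ and $d\in\{2,3\}$, it holds for every $s>d/2-1$, with $E=\mathbb H^{\alpha,4}$ and $\max(0,s-1)<\alpha<s+1-d/2$.*

(ii) *Let $\theta<(d+2)/6$, $s>d+2$ and $s_0>s-d/2$. There is a bounded Borel map $B:[0,1]\times\mathbb H^0\to H$, Hölder continuous in $u$ uniformly in $t$ and with values in a plane of constant vector fields, with the following property. For every $u_0\in\mathbb H^{s_0}$, equation* (1.2) *has solutions, none of them is strong, and pathwise uniqueness fails.*

In (ii) a solution need only be continuous in $\mathbb H^r$ for some $r>d/2+1$, and its lifetime may be arbitrarily short. The equation with $B=0$ is locally well posed, and Girsanov's theorem gives local uniqueness in law for (1.2).

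**Remark 1.4.** The exponent can be guessed as follows. In the norm of $H$, the mode $k$ of $u$ has size $|k|^{-\theta}$, and it keeps its memory for a time $|k|^{-2\theta}$. Changing the mean velocity by $\delta$ turns its phase by $\delta|k|^{1-2\theta}$. So the difference of two solutions has squared $H$-norm of order $\delta^2\sum_k|k|^{2-6\theta}$. This is finite exactly when $\theta>(d+2)/6$.

In $\mathbb R^d$, pathwise uniqueness for bounded Borel drift is due to Zvonkin [19] and Veretennikov [17]. In Hilbert spaces, Hölder drifts were treated in [5] and Borel drifts in [6]. Our starting point [7] adds the gradient of a convex potential. The results of [6, 7] hold for almost every initial condition. Later results for every initial condition and general nonlocal drifts assume a Hölder or Dini modulus [1, 2, 15, 18]. Of these, [1] treats Hölder perturbations of Burgers and Navier–Stokes type equations. Theorem 1.2 needs no modulus, no gradient structure and no invariant measure.

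The counterexamples closest to (ii) use a drift depending on the whole past [16], a drift bounded only in a negative Hölder norm [11], or a drift with values outside $H$ [15]. Ours is a bounded function of the time and the present state, with values in $H$.

Theorem 1.2 rests on two ingredients. First, the transition operators of (1.1) satisfy a reverse Poincaré inequality (see [3]) up to summable errors. We derive it from the Bismut–Elworthy–Li formula [8], after a truncation as in [9]. Second, we expand the difference of two drifts by conditioning at dyadic time lags, in the spirit of stochastic sewing [14]. The variances at different lags have a bounded sum, and this leads to an Osgood inequality.

For (ii) we amplify a small difference of mean velocities on time windows accumulating at $0$. Such windows go back to Tsirelson [16], and amplification by a central limit effect is used by Hess-Childs and Rowan [11]. Here the transport term copies the difference into the phases of many Fourier modes. A drift obtained by running Zvonkin's transformation backwards then reads it. The effect of transport on high modes is also central to [4], which compares laws rather than paths.

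The case $\theta=(d+2)/6$ remains open. We do not address continuation after a possible blow-up, nor the general convex potentials of [7].

Section 2 deals with existence and Section 3 with the transition operators. Theorem 1.2 is proved in Section 4 and Theorem 1.3(ii) in Sections 5 and 6. Section 7 contains the applications, including Theorem 1.3(i).

## 2. Existence

We identify $W$ with the sequence of its coordinates. For a bounded progressive $H$-valued functional $b$ on $C([0,1];\mathbb R^{\mathbb N})$, consider
$$w_t=W_t+\int_0^tb(r,w)\,dr.\tag{2.1}$$

**Lemma 2.1.** (i) *Equation* (2.1) *has a weak solution, and the law of $(w,W)$ is unique. The law of $w$ has density $\exp(\int\langle b,dw\rangle-\frac12\int|b|^2dr)$ with respect to Wiener measure.*

(ii) *If $(w,W)$ satisfies* (2.1) *up to a stopping time $\zeta$, then it agrees on $[0,\zeta]$ with a pair that solves* (2.1) *on $[0,1]$ under an equivalent probability.*

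*Proof.* Part (i) is Girsanov's theorem. For (ii), put $w'=W+\int_0^{\cdot\wedge\zeta}b(r,w)dr$ and $W'=w'-\int_0^\cdot b(r,w')dr$. By Girsanov's theorem, $W'$ is a Brownian motion under an equivalent probability. ∎

We also use the Yamada–Watanabe construction [13]. Two weak solutions, even of different equations, can be realized on one filtered space with the same $W$. If pathwise uniqueness holds, all solutions are given by one adapted Borel functional of $W$.

**Lemma 2.2.** *To prove Theorem 1.2, it suffices to prove pathwise uniqueness on $[0,1]$ when $F$, $DF$ and $B$ are bounded.*

*Proof.* Fix a smooth cutoff $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Multiply $F$ and $B$ by $\vartheta(|\cdot|_E/R)$. We have $\|e^{tA}\|_{H_{-\beta}\to H_a}\le Ct^{-a-\beta}$ and $a+\beta<1$. So Picard iteration gives a unique solution $\Phi(W)$ of the truncated equation with $B=0$.

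The solutions of the truncated equation are then the processes $\Phi(w)$, where $w$ solves (2.1) with $b(t,w)=B(t,\Phi_t(w))$. In particular, weak solutions exist. Under pathwise uniqueness they all satisfy $X_t=\psi_t(W|_{[0,t]})$ for fixed Borel maps $\psi_t$.

By Lemma 2.1(ii), every solution of (1.1) satisfies this identity until it dies or leaves the ball of radius $R$. Let $R\to\infty$. ∎

## 3. Regularity theory for the transition operators

In this section and the next, $F$, $DF$ and $B$ are bounded. Let $\phi_{r,t}(x)$ be the solution with $B=0$ started from $x$ at time $r$, and put $P_tf(x)=\mathbb Ef(\phi_{0,t}(x))$.

For uniformly bounded operators $G_q:E\to H_{-\beta}$ and $g\in H$, consider
$$\mathcal J_{r,t}g=e^{(t-r)A}g+\int_r^te^{(t-q)A}G_q\mathcal J_{r,q}g\,dq.$$
The singular Gronwall lemma gives the first of the bounds
$$|\mathcal J_{r,t}g|_a\le C(t-r)^{-a}|g|,\qquad|\mathcal J_{r,t}g|\le C|g|.\tag{3.1}$$
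Inserting it in the equation gives the second.

Take $G_q=DF(\phi_{0,q}(x))$ and define, for bounded Borel $f$,
$$\nabla_gP_tf(x):=\mathbb E\Big[f(\phi_{0,t}(x))\,\frac1t\int_0^t\langle\mathcal J_{0,q}g,dW_q\rangle\Big].$$
For $f\in C_b^1(E)$ this equals $\mathbb E[Df(\phi_{0,t}(x))\mathcal J_{0,t}g]$. To see this, shift $W$ by $\epsilon t^{-1}\int_0^\cdot\mathcal J_{0,q}g\,dq$, differentiate Girsanov's identity at $\epsilon=0$, and use $\mathcal J_{q,t}\mathcal J_{0,q}=\mathcal J_{0,t}$.

The stochastic integral is centered. Hence, for real or $H$-valued $f$,
$$|\nabla_gP_tf|^2\le Ct^{-1}|g|^2\big(P_t|f|^2-|P_tf|^2\big).\tag{3.2}$$
Moreover, for $z\in H_a$,
$$P_tf(x+z)-P_tf(x)=\int_0^1\nabla_zP_tf(x+\lambda z)\,d\lambda.\tag{3.3}$$
For $f\in C_b^1$ this is the chain rule. It extends to bounded Borel $f$ by the monotone class theorem.

**Proposition 3.1.** *There are Markov kernels $Q_{r,t}$ such that every solution on $[0,1]$ satisfies $\mathbb E[f(X_t)\mid\mathcal F_r]=Q_{r,t}f(X_r)$. Let $f:E\to H$ be Borel with $|f|\le1$, let $z\in H_a$, and put $\tau=t-r$ and $V_{r,t}f=Q_{r,t}|f|^2-|Q_{r,t}f|^2$. Then*
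$$\tau\,|Q_{r,t}f(x+z)-Q_{r,t}f(x)|^2\le C|z|^2\big(V_{r,t}f(x)+\sqrt\tau\big)+C\min\big(\tau,\,|z|^3\tau^{-1/2}\big).\tag{3.4}$$

*Proof.* Let $f\in C_b^1$ and $q<q'\le t$. Compare the two processes obtained from $X$ by switching off $B$ at time $q$ and at time $q'$. They stay within $C(q'-q)^{1-a}$ of each other in $E$. Their difference at time $t$ is $\int_q^{q'}\mathcal J_{p,t}B(p,X_p)dp$, where $G$ is the average of $DF$ along the segment joining them.

Sum over a partition of $[r,t]$ and let the mesh tend to $0$. By (3.1) and the continuity of $DF$ and $Df$,
$$f(X_t)-f(\phi_{r,t}(X_r))=\int_r^tDf(\phi_{q,t}(X_q))\,\mathcal J_{q,t}B(q,X_q)\,dq,$$
where $\mathcal J_{q,t}$ is now the linearization along $\phi_{q,\cdot}(X_q)$. With $R_{q,t}f(x)=\nabla_{B(q,x)}P_{t-q}f(x)$, conditioning gives
$$\mathbb E[f(X_t)\mid\mathcal F_r]=P_{t-r}f(X_r)+\int_r^t\mathbb E[R_{q,t}f(X_q)\mid\mathcal F_r]\,dq.$$
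Since $\|R_{q,t}f\|_\infty\le C(t-q)^{-1/2}\|f\|_\infty$, this identity extends to bounded Borel $f$ and can be iterated.

Put $R^{(1)}=R$ and $R^{(m+1)}_{q,t}=\int_q^tR_{q,p}R^{(m)}_{p,t}dp$. Then $\|R^{(m)}_{q,t}\|\le C^m(t-q)^{m/2-1}/\Gamma(m/2)$. We obtain the first assertion with
$$Q_{r,t}=P_{t-r}+\int_r^tP_{q-r}\sum_{m\ge1}R^{(m)}_{q,t}\,dq.$$
Applying it to a solution started from $x$ at time $r$ shows that $Q_{r,t}$ is a Markov kernel.

For $|f|\le1$, the function $(Q_{r,t}-P_\tau)f$ is bounded by $C\sqrt\tau$. By (3.2) and (3.3), its increment between $x$ and $x+z$ is at most
$$C|z|\int_r^t(q-r)^{-1/2}(t-q)^{-1/2}dq\le C|z|.$$
Applying (3.2) and (3.3) to $f$ and to $|f|^2$, we also get, for $0\le\lambda\le1$,
$$\big(P_\tau|f|^2-|P_\tau f|^2\big)(x+\lambda z)\le V_{r,t}f(x)+C\sqrt\tau+C|z|\tau^{-1/2}.$$
Insert this in (3.2) and use (3.3). This gives (3.4) with $|z|^3\tau^{-1/2}$ in place of the minimum. Finally, the left side of (3.4) never exceeds $4\tau$. ∎

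## 4. Proof of Theorem 1.2

Set $\mathcal F_r=\mathcal F_0$ for $r<0$. For a bounded progressive $H$-valued process $D$, put
$$\Xi_t=\int_0^te^{(t-r)A}D_r\,dr,\qquad\mathcal N_t(D)^2=\sup_{r\le t}|\Xi_r|^2+\int_0^t|\Xi_r|_{1/2}^2\,dr.$$

**Lemma 4.1.** *If $\mathbb E[D_r\mid\mathcal F_{r-\tau}]=0$ for all $r$, then $\mathbb E\,\mathcal N_t(D)^2\le C\tau\int_0^t\mathbb E|D_r|^2dr$.*

*Proof.* It suffices to treat one coordinate, with eigenvalue $-\lambda$, and to obtain an absolute constant.

Integration by parts gives $\sup_{r\le t}|\Xi_r|\le2\sup_{r\le t}|\int_0^rD|$. Cut $[0,t]$ into consecutive intervals $I_i$ of length $\tau$, the last possibly shorter. The integrals $\int_{I_i}D$ with $i$ even are martingale differences, and so are those with $i$ odd. The squared integral of $D$ over any part of $I_i$ is at most $\tau\int_{I_i}D^2$. Doob's inequality therefore bounds the supremum.

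Since $D_q$ and $D_{q'}$ are orthogonal for $|q-q'|\ge\tau$, we also have $\mathbb E\,\Xi_r^2\le2\tau\int_0^re^{-2\lambda(r-q)}\mathbb ED_q^2\,dq$. Multiply by $\lambda$ and integrate in $r$. ∎

Let $X,Y$ be two solutions on $[0,1]$ with the same $x$ and $W$. Put
$$Z=X-Y,\qquad Z_t^*=\sup_{r\le t}|Z_r|,\qquad D_t=B(t,X_t)-B(t,Y_t).$$
The mild equation shows that $Z$ is bounded in $H_a$.

*Step 1 (A pathwise bound).* We have
$$|Z_t|_a\le|\Xi_t|_a+C\int_0^t(t-r)^{-a-\beta}|Z_r|_a\,dr,\qquad|Z_t|\le|\Xi_t|+C\int_0^t(t-r)^{-\beta}|Z_r|_a\,dr.$$
The first inequality and the interpolation bound $|\Xi|_a\le|\Xi|^{1-2a}|\Xi|_{1/2}^{2a}$ give $\|Z\|_{L^{1/a}(0,t;H_a)}\le C\mathcal N_t(D)$, where $1/0=\infty$. Since $\beta<1-a$, Hölder's inequality in the second yields
$$Z_t^*\le C\mathcal N_t(D).\tag{4.1}$$

*Step 2 (A square function bound).* Let $\tau_j=2^{-j}$ and $D_t^j=\mathbb E[D_t\mid\mathcal F_{t-\tau_j}]$, in the version given by Proposition 3.1. Then $D_t^j=0$ for $t\le\tau_j$. In particular, $D^0=0$. We claim that
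$$\sum_j\tau_j\,\mathbb E|D_t^j|^2\le C\,\mathbb E(Z_t^*)^2.\tag{4.2}$$

Fix $t$, and put
$$r_j=(t-\tau_j)^+,\qquad m_j=\mathbb E[B(t,Y_t)\mid\mathcal F_{r_j}],\qquad v_j=\mathbb E\big[|m_{j+1}-m_j|^2\mid\mathcal F_{r_j}\big].$$
For $t>\tau_j$, apply (3.4) on $[r_j,r_{j+1}]$ with $f=Q_{r_{j+1},t}B(t,\cdot)$, $x=Y_{r_j}$ and $z=Z_{r_j}$. This gives
$$\tau_j|D_t^j|^2\le C(Z_{r_j}^*)^2v_j+C(Z_t^*)^2\sqrt{\tau_j}+C\min\big(\tau_j,(Z_t^*)^3\tau_j^{-1/2}\big).$$
The last two terms have sum at most $C(Z_t^*)^2$. For the first, orthogonality of martingale increments gives $\mathbb E[\sum_{j\ge i}v_j\mid\mathcal F_{r_i}]\le\|B\|_\infty^2$. Therefore
$$\mathbb E\sum_j(Z_{r_j}^*)^2v_j=\mathbb E\sum_{i\ge1}\big((Z_{r_i}^*)^2-(Z_{r_{i-1}}^*)^2\big)\sum_{j\ge i}v_j\le\|B\|_\infty^2\,\mathbb E(Z_t^*)^2.$$
This proves (4.2).

*Step 3 (Conclusion).* For $L\ge1$ write
$$D=\sum_{j<L}(D^{j+1}-D^j)+(D-D^L).$$
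Lemma 4.1 applies to these terms with $\tau=\tau_j$ and $\tau=\tau_L$, respectively. By (4.1), the Cauchy–Schwarz inequality and (4.2),
$$\mathbb E(Z_t^*)^2\le CL\int_0^t\mathbb E(Z_r^*)^2dr+CL2^{-L},$$
with $C$ independent of $L$.

If $Z=0$ on $[0,t_0]$, Gronwall's lemma gives $\mathbb E(Z_t^*)^2\le CL2^{-L}e^{CL(t-t_0)}$. Letting $L\to\infty$, we get $Z_t=0$ for $t-t_0<(\log2)/C$. Finitely many such steps cover $[0,1]$, and Lemma 2.2 completes the proof. ∎

## 5. Proof of Theorem 1.3(ii)

Put $\kappa=(d+2)/2-3\theta>0$. We choose three parameters, in this order: a small $\varepsilon>0$, a large $M$, and a large $N_1$. They depend only on $d,\theta,s,s_0$. Let
$$\alpha=s-d/2-\varepsilon>d/2+2.$$
In Sections 5 and 6, $|\cdot|$ and $(\cdot,\cdot)$ denote the norm and Hermitian product of $L^2(\mathbb T^d;\mathbb C^d)$, for normalized Lebesgue measure.

### 5.1. Construction of the drift

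Define
$$N_{j+1}=N_j^{1+\varepsilon/M},\qquad t_j=N_j^{-4(d+5)\varepsilon},\qquad\delta_j=N_j^{-M}.$$
Let $\mathbf e_j$ be the first coordinate vector of $\mathbb R^d$ for odd $j$ and the second for even $j$. On the window $(t_{j+1},t_j]$, the drift will turn a difference of mean velocities of size $\delta_{j+1}$ in direction $\mathbf e_{j+1}$ into one of size $\delta_j$ in direction $\mathbf e_j$.

Fix $j$, and abbreviate $N=N_j$, $e=\mathbf e_{j+1}$ and
$$\eta=N^{-4\varepsilon},\quad T=t_j=\eta^{d+5},\quad\delta=\delta_{j+1}=N^{-M-\varepsilon},\quad\bar\delta=N^{2\varepsilon}\delta,\quad\rho=N^{5\varepsilon/2}T^{-1/2}\delta.$$
We write $O_*(x)$ for a quantity bounded by a constant times $N^Cx$, where the exponent $C$ does not depend on $M$. By the choice of $M$, terms $O_*(\rho)$ are smaller than any of the fixed powers of $N$ that occur below.

*Modes.* Let $S=\{k\in\mathbb Z^d:|k-Ne|<\eta N\}$. Fix a smooth function $0\le\varphi\le1$ that is supported in the open unit ball and equals $1$ on the ball of radius $\frac12$. Define
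$$\widehat{Ku}(k)=\langle k\rangle^s\varphi\Big(\frac{k-Ne}{\eta N}\Big)\hat u(k).$$
Then $|Ku|\le\|u\|_s$.

Let $u_i$ be the coordinates of $u$ along those elements of the real trigonometric orthonormal basis of $H$ whose frequencies lie in $\pm S$. There are at most $CN^d$ of them. For $\mathcal A(u)=-\Lambda u-\Pi\operatorname{div}(u\otimes u)$ we have
$$|\mathcal A(u)_i|\le CN^{s+d+2}(1+\|u\|_0^2).\tag{5.1}$$

*Cells.* Divide the space of the coordinates $u_i$ into lattice cubes of side $\ell=N^{-s-4d-2}$. Let $c(u)$ be the center of the cube containing $(u_i)$, regarded as a vector field.

Take a smooth $1$-periodic function $0\le\chi_0\le1$ which vanishes within $N^{-2d}$ of $\mathbb Z$, equals $1$ at distance at least $2N^{-2d}$ from $\mathbb Z$, and has its first three derivatives $O_*(1)$. Put $\chi(u)=\prod_i\chi_0(u_i/\ell)$.

For a center $c$, define
$$q_c(u)=\gamma_c^{-1}\operatorname{Im}(Ku,Kc),$$
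where $\gamma_c$ is chosen so that $q_c$ has norm $1$ on $H$. All coordinates of $c$ are nonzero, so $0<\gamma_c\le|Kc|$.

*Profile.* Choose a prime $p\in[N^{s+1},2N^{s+1}]$ and $g_0\in C_c^\infty(0,1)$ with $\int(g_0')^2=\frac12$. Using the Legendre symbol, define
$$g(\xi)=\sum_{m\in\mathbb Z}\Big(\frac mp\Big)g_0(\xi-m),\qquad\Gamma(\xi,\xi')=\big(g'(\xi+\xi')-g'(\xi)\big)^2.$$
Let $\bar\Gamma(\xi')$ be the mean of $\Gamma(\cdot,\xi')$ over its period $p$. The identity $\sum_{m\bmod p}(\frac mp)(\frac{m+l}p)=-1$, valid for $p\nmid l$, gives
$$\bar\Gamma(\xi')=1+O(1/p)\qquad\text{for }1\le|\xi'|\le p-1.\tag{5.2}$$

*The drift.* The function
$$U(u)=N^{-\varepsilon}\rho^2\chi(u)\,g\big(q_{c(u)}(u)/\rho\big)$$
is smooth in the coordinates $u_i$, because $\chi$ vanishes near the faces of the cubes. Set
$$B(t,u)=-\vartheta(\|u\|_0/N)\sum_i\Big(\tfrac12\partial_i^2U(u)+\mathcal A(u)_i\,\partial_iU(u)\Big)\,\mathbf e_j,\qquad t_{j+1}<t\le t_j.\tag{5.3}$$
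Put $B=0$ for $t=0$ and for $t>t_1$.

Since $q_c$ has norm $1$, on this window we have $|B|\le CN^{-\varepsilon}+O_*(\rho)\le CN^{-\varepsilon}$. The Lipschitz constant of $B(t,\cdot)$ on $\mathbb H^0$ is $O_*(N^M)$. By interpolation, $B$ is Hölder continuous in $u$, with exponent and constant independent of $j$.

### 5.2. Nonexistence of strong solutions

Fix $u_0\in\mathbb H^{s_0}$ and $R=\|u_0\|_\alpha+1$. From now on constants may depend on $u_0$.

We first recall the local theory for $B=0$. Multiply the nonlinearity by $\vartheta(\|u\|_\alpha/R)$ and take $\alpha<\alpha'<s-d/2$, so that $W$ takes values in $\mathbb H^{\alpha'}$. The commutator estimate of [12] gives
$$|\langle u\cdot\nabla u,u\rangle_{\alpha'}|\le C\|\nabla u\|_\infty\|u\|_{\alpha'}^2.$$
With Itô's formula, this bounds $\mathbb E\sup_t\|u\|_{\alpha'}^2$ for the Galerkin approximations. Compactness gives a weak solution that is continuous in $\mathbb H^\alpha$.

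Before the cutoff acts, the $L^2$ energy estimate gives pathwise uniqueness among spatially Lipschitz solutions. So, for a driving path $w$, the solution is an adapted functional $\Phi(w)$ until the time $\sigma(w)>0$ at which its $\mathbb H^\alpha$-norm reaches $R$ (or until time $1$).

Put $b(t,w)=B(t,\Phi_t(w))1_{t<\sigma(w)}$. If $w$ solves (2.1), then $\Phi(w)$ solves (1.2) up to $\sigma(w)$. Thus solutions exist.

For $J\ge1$, consider (2.1) with the two drifts
$$b^J=b\,1_{t>t_J},\qquad\tilde b^J=b^J+\delta_Jt_J^{-1}\mathbf e_J1_{t\le t_J}.$$
Realize their solutions $w^J,\tilde w^J$ with the same $W$, and set
$$Y=\Phi(w^J),\qquad X=\Phi(\tilde w^J),\qquad\sigma=\sigma(w^J)\wedge\sigma(\tilde w^J),\qquad h=\tilde w^J-w^J.$$
Up to $\sigma$, the constant field $h_t$ is the spatial mean of $X_t-Y_t$. Define
$$\Omega_j=\Big\{\sigma>t_j,\quad\sup_{t\le t_j}|h_t|\le N_j^\varepsilon\delta_j,\quad|h_{t_j}\cdot\mathbf e_j|\ge\delta_j\Big\}.$$

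**Proposition 5.1.** *There are $j_0$ and $C$, independent of $J$, such that for $j_0\le j<J$,*
$$\mathbb P\big((\Omega_{j+1}\cap\{\sigma>t_j\})\setminus\Omega_j\big)\le CN_j^{-\varepsilon/8}.$$

The proof is given in Section 6. We now deduce the theorem from it.

We have $\Omega_J=\{\sigma>t_J\}$. The Girsanov densities of $w^J$ and $\tilde w^J$ are bounded in $L^2$, so $\mathbb P(\sigma\le t)\to0$ as $t\to0$, uniformly in $J$. Since $\sum_jN_j^{-\varepsilon/8}<\infty$, Proposition 5.1 gives
$$\lim_{j\to\infty}\ \inf_{J>j}\ \mathbb P(|h_{t_j}|\ge\delta_j)=1.\tag{5.4}$$

Suppose that (1.2) has a strong solution $(u,\zeta)$, and put $w'=W+\int_0^{\cdot\wedge\zeta}B(r,u_r)dr$. By the $L^2$ estimate, $u=\Phi(w')$ up to the positive time $\zeta\wedge\sigma(w')$. Hence $w'$ solves (2.1) up to that time, and it is adapted to $W$.

Let $\pi$ denote the zero Fourier mode. By Lemma 2.1, there are Borel maps $\psi_t$ such that the weak solution $(w,W)$ of (2.1) satisfies
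$$a_t:=\mathbb P\big(\pi w_t=\psi_t(W)\big)\longrightarrow1\qquad\text{as }t\to0.$$

As $J\to\infty$, the law of $w^J$ converges to that of $w$ in total variation, by Lemma 2.1(i). Also $W=w^J-\int_0^\cdot b(r,w^J)dr+O(t_J)$. So $(w^J,W)$ converges in law to $(w,W)$. The law of $W$ is fixed, and $\psi_t$ is a limit in probability of continuous maps. Therefore $\pi w_t^J-\psi_t(W)$ converges in law to $\pi w_t-\psi_t(W)$, and
$$\liminf_{J\to\infty}\mathbb P\big(|\pi w_{t_j}^J-\psi_{t_j}(W)|<\delta_j/2\big)\ge a_{t_j}.$$
The same holds for $\tilde w^J$. Hence $\liminf_J\mathbb P(|h_{t_j}|<\delta_j)\ge2a_{t_j}-1$, which contradicts (5.4). So no solution is strong.

Finally, suppose that pathwise uniqueness held for (1.2). For any two solutions $w,w'$ of (2.1), the processes $\Phi(w)$ and $\Phi(w')$ would agree until they left the ball together. This forces $w=w'$. The Yamada–Watanabe theorem would then give a strong solution, which we have excluded. ∎

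## 6. Main lemmata

We keep the abbreviations of Section 5.1 and take $j<J$ large. Let
$$\varsigma=T\wedge\sigma\wedge\inf\{t:|h_t|\ge\bar\delta\},\qquad\langle\!\langle f\rangle\!\rangle=\frac1T\,\mathbb E\int_0^\varsigma f_t\,dt,\qquad[f]=\langle\!\langle|f|^2\rangle\!\rangle^{1/2}.$$
All processes are considered on $[0,\varsigma]$. Put $\iota_t=1_{\Omega_{j+1}}1_{t>t_{j+1}}$.

On $\Omega_{j+1}$ we have $|h|\le N^{3\varepsilon/2}\delta\le\bar\delta/4$ up to time $t_{j+1}$, so $\varsigma>t_{j+1}$. On this event, $h\cdot e$ is constant on $[t_{j+1},T]$ and has modulus at least $\delta$.

Let $\mu=N^{2\theta}$ if $\theta>0$, and $\mu=0$ if $\theta=0$. On $S$, the symbol of $\Lambda$ is $\mu(1+O(\eta))$. Define
$$\tau=(\mu+T^{-1})^{-1},\qquad n=\mathbb E|KW_1|^2\asymp(\eta N)^d,\qquad\omega=\sqrt{n\tau},$$
$$Z=X-Y,\qquad y=KY,\qquad z=KZ.$$

**Lemma 6.1.** *We have*
$$dy=(-\Lambda y-Y\cdot\nabla y+r_1)\,dt+K\,dW,\qquad\dot z=-\Lambda z-Y\cdot\nabla z-iN(h\cdot e)y+r_2,$$
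*with*
$$|r_1|\le C\eta\omega/\tau,\qquad[r_2]\le C\eta N\bar\delta\omega,\qquad[y]\le C\omega,\qquad[z]\le C\tau N\bar\delta\omega.$$
*Moreover, $\|Z\|_0\le C\bar\delta$.*

*Proof. Step 1 (Energy estimate).* The field $Z'=Z-h$ starts from $0$ and solves
$$\partial_tZ'+\Lambda Z'+\Pi(X\cdot\nabla Z'+Z'\cdot\nabla Y)=-h\cdot\nabla Y.$$
Since $\alpha-1>d/2+1$ and $\|X\|_\alpha,\|Y\|_\alpha\le R$, the energy estimate in $\mathbb H^{\alpha-1}$ gives
$$\sup_{t\le\varsigma}\|Z'\|_{\alpha-1}^2+\int_0^\varsigma\|\Lambda^{1/2}Z'\|_{\alpha-1}^2dt\le CT^2\bar\delta^2.$$
Write $f_>$ for the part of $f$ with frequencies $|k|>N/4$. It follows that
$$\|Z'\|_{\alpha-1}\le CT\bar\delta,\qquad[Z_>]\le CN^{1-\alpha}\sqrt{T\tau}\,\bar\delta.\tag{6.1}$$

*Step 2 (Commutators).* For divergence-free $v$ and $f$, let $\mathcal C(v,f)=K\Pi(v\cdot\nabla f)-v\cdot\nabla Kf$. If $\mathfrak m$ is the symbol of $K\Pi$, then
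$$\widehat{\mathcal C}(k)=i\sum_l\big(\hat v(k-l)\cdot l\big)\big(\mathfrak m(k)-\mathfrak m(l)\big)\hat f(l).$$
Only terms with $k\in S$ or $l\in S$ contribute. For them, $\hat v(k-l)\cdot l=\hat v(k-l)\cdot k$ has modulus at most $2N|\hat v(k-l)|$.

If $|l|>N/4$, use $|\nabla\mathfrak m|\le CN^s/(\eta N)$. If $|l|\le N/4$, then $|k-l|>N/4$, and the term is at most $CN^s|l|\,|\hat f(l)|\,|\hat v(k-l)|$. Young's inequality and $\alpha-2>d/2$ give
$$|\mathcal C(v,f)|\le C\eta^{-1}N^s\big(\|\nabla v\|_{\alpha-2}\,|f_>|+\|\nabla f\|_{\alpha-2}\,|v_>|\big).\tag{6.2}$$
The choice $T=\eta^{d+5}$ ensures that
$$\eta^{-1}N^{s-\alpha}\sqrt T\le C\eta\sqrt n.\tag{6.3}$$

*Step 3 (The equation for $y$).* The operator $K$ annihilates constant fields, and hence the drift. So the equation holds with $r_1=-\mathcal C(Y,Y)$. By (6.2) and (6.3), $|r_1|\le C\eta\sqrt{n/T}\le C\eta\omega/\tau$.

Since $Y\cdot\nabla$ is skew-adjoint,
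$$d|y|^2=\big(n-2(\Lambda y,y)+2\operatorname{Re}(r_1,y)\big)dt+2\operatorname{Re}(y,K\,dW).\tag{6.4}$$
Because $s_0>s-d/2$, for small $\varepsilon$ we have $|y_0|^2\le CN^{2(s-s_0)}\le CnT$. Apply Itô's formula to $e^{-t/T}|y|^2$ and take expectations. This gives $[y]^2\le C\omega^2+C\eta\omega[y]$, so $[y]\le C\omega$.

*Step 4 (The equation for $z$).* Writing $X\cdot\nabla X-Y\cdot\nabla Y=Y\cdot\nabla Z+Z\cdot\nabla X$, we find
$$-r_2=\mathcal C(Y,Z)+\mathcal C(Z,X)+\big(h\cdot\nabla y-iN(h\cdot e)y\big)+Z'\cdot\nabla y+Z\cdot\nabla z.$$
By (6.1) and (6.2), the two commutators are at most $C\eta^{-1}N^s(|Z_>|+T\bar\delta N^{-\alpha})$. Since $\theta\le1$, we have $T\le CN\sqrt{T\tau}$. So (6.1) and (6.3) bound their $[\cdot]$-norms by $C\eta N\bar\delta\omega$.

The third and fourth terms are at most $C\eta N\bar\delta|y|$, by the definition of $S$ and because $T\le\eta$. The last term is $O_*(\bar\delta^2)$. This proves the bound on $r_2$.

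Finally, $z_0=0$. Differentiating $e^{-t/T}|z|^2$ gives $[z]\le C\tau(N\bar\delta[y]+[r_2])$. ∎

The next lemma says that, most of the time, $q_c$ separates $X$ from $Y$ at the scale $\rho$. It is the only place where $\kappa>0$ is used.

**Lemma 6.2.** *Let $\xi'=q_{c(Y)}(Z)/\rho$. Then $|\xi'|\le p-1$, and $\langle\!\langle\iota\,1_{|\xi'|<1}\rangle\!\rangle\le CN^{-\varepsilon}$.*

*Proof.* The upper bound follows from $|q_c(Z)|\le CN^s\|Z\|_0\le CN^s\rho$.

For the lower bound we use an occupation estimate. Suppose that, on $\Omega_{j+1}$ and after time $t_{j+1}$, a real process satisfies
$$d\Theta=(f-2\mu\Theta+r)\,dt+dm,$$
where $f\ge0$ and $m$ is a martingale with $d\langle m\rangle=\mathsf v\,dt$. Let $\psi$ be smooth and nondecreasing, with $\psi'=1$ on $[-1,1]$ and $\psi'=0$ outside $[-2,2]$. For $\lambda>0$, Itô's formula for $\lambda\psi(\Theta/\lambda)$ gives
$$\langle\!\langle\iota f1_{|\Theta|\le\lambda}\rangle\!\rangle\le C\big(\lambda/\tau+\langle\!\langle|r|\rangle\!\rangle+\langle\!\langle\mathsf v\rangle\!\rangle/\lambda\big).\tag{6.5}$$

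First take $\Theta=|y|^2$. By (6.4) and Lemma 6.1, we have $f=n$, $\langle\!\langle|r|\rangle\!\rangle\le C\eta n$ and $\mathsf v\le4|y|^2$. For small $\varepsilon$ we have $n\ge\eta^{-2}$. With $\lambda=N^{-\varepsilon}\omega^2$, we obtain
$$\langle\!\langle\iota\,1_{|y|^2\le N^{-\varepsilon}\omega^2}\rangle\!\rangle\le CN^{-\varepsilon}.\tag{6.6}$$

Next take $\Theta=-\operatorname{sgn}(h\cdot e)\operatorname{Im}(z,y)$. The two transport terms cancel in $d(z,y)$. Thus $f=N|h\cdot e|\,|y|^2\ge N\delta|y|^2$ and $\mathsf v\le|z|^2$. Also
$$|r|\le C\eta\mu|z||y|+|r_2||y|+|z||r_1|,\qquad\text{so}\qquad\langle\!\langle|r|\rangle\!\rangle\le C\eta N\bar\delta\omega^2.$$
With $\lambda=\eta\tau N\bar\delta\omega^2$, the right side of (6.5) is at most $C\eta N\bar\delta\omega^2$. Together with (6.6), this gives
$$\langle\!\langle\iota\,1_{|\operatorname{Im}(z,y)|\le\lambda}\rangle\!\rangle\le CN^{-\varepsilon}+C\eta N^\varepsilon\bar\delta/\delta\le CN^{-\varepsilon}.$$

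Now use Chebyshev's inequality for $y$ and $z$. Outside a set of $\langle\!\langle\iota\,\cdot\rangle\!\rangle$-measure $CN^{-\varepsilon}$, we have
$$|\operatorname{Im}(z,y)|>\lambda,\qquad|y|\le N^\varepsilon\omega,\qquad|z|\le N^{1+\varepsilon}\tau\bar\delta\omega.$$
Moreover, $|Kc(Y)-y|\le C\ell N^{d/2}\le\frac12\eta N^{-\varepsilon}\omega$. So outside that set, $|\operatorname{Im}(z,Kc(Y))|\ge\lambda/2$ and $\gamma_{c(Y)}\le2N^\varepsilon\omega$. Hence
$$|q_{c(Y)}(Z)|\ge\tfrac14N^{-3\varepsilon}\,N\sqrt n\,\tau^{3/2}\,\delta.$$
Since $\tau\ge\frac12TN^{-2\theta}$, this is at least a positive constant times $N^{\kappa-C_d\varepsilon}\rho$, where $C_d$ depends only on $d$. For small $\varepsilon$ and large $N$, it exceeds $\rho$. ∎

The function $U$ does not depend on the zero mode, and the cutoff in (5.3) equals $1$ along $X$ and $Y$ once $N\ge R$. So Itô's formula gives, on $\Omega_{j+1}$ and for $t_{j+1}\le t\le\varsigma$,
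$$h_t=h_{t_{j+1}}+\big(\mathsf M_t+O(\rho^2)\big)\mathbf e_j,\qquad\mathsf M_t=\sum_i\int_0^{t\wedge\varsigma}\iota\,\big(\partial_iU(X)-\partial_iU(Y)\big)\,dW_i.\tag{6.7}$$

**Lemma 6.3.** *Let $v=N^{-2\varepsilon}\rho^2$. Then $\langle\mathsf M\rangle_T\le CvT$, and*
$$\mathbb E\Big[1_{\Omega_{j+1}}\big|\langle\mathsf M\rangle_T-v(\varsigma-t_{j+1})\big|\Big]\le CN^{-\varepsilon}vT.$$

*Proof.* The coordinates of $X$ and $Y$ differ by $O_*(\rho)$, which is less than $\ell N^{-2d}$. So either they lie in the same cube, or $\chi$ vanishes near both. Also $\chi(X)-\chi(Y)=O_*(\rho)$. With $\xi=q_{c(Y)}(Y)/\rho$, it follows that
$$\sum_i\big(\partial_iU(X)-\partial_iU(Y)\big)^2=v\big(\chi(Y)^2\,\Gamma(\xi,\xi')+O_*(\rho)\big).$$
This proves the first assertion. For the second, we replace $\Gamma$ by $\bar\Gamma$, then $\bar\Gamma$ by $1$, and then $\chi^2$ by $1$.

Write $\Gamma-\bar\Gamma=\frac12\partial_\xi^2\Psi$, where $\Psi(\xi,\xi')$ is $p$-periodic in $\xi$ with mean zero. Then $\Psi$ and its derivatives up to order two are $O_*(1)$. Apply Itô's formula to $\rho^2\chi(Y)^2\Psi(\xi,\xi')$, which is a smooth function of the coordinates of $Y$ and $Z$. By (5.1) these coordinates have drifts $O_*(1)$, and those of $Z$ have no martingale part. Apart from $\chi^2(\Gamma-\bar\Gamma)$, every integrand and boundary term is therefore $O_*(\rho)$. Thus
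$$\mathbb E\Big|\int_0^\varsigma\iota\,\chi(Y)^2(\Gamma-\bar\Gamma)\,dt\Big|=O_*(\rho).$$

By (5.2) and Lemma 6.2, $\langle\!\langle\iota\,|\bar\Gamma(\xi')-1|\rangle\!\rangle\le CN^{-\varepsilon}$.

Finally, write $1-\chi_0=\int_0^1(1-\chi_0)+\frac12\Psi_0''$, with $\Psi_0$ periodic and $|\Psi_0|+|\Psi_0'|\le C$. Itô's formula for $\ell^2\Psi_0(Y_i/\ell)$ and (5.1) give $\langle\!\langle1-\chi_0(Y_i/\ell)\rangle\!\rangle\le CN^{-2d}$. Summing over $i$, we get $\langle\!\langle1-\chi(Y)^2\rangle\!\rangle\le CN^{-d}$. ∎

*Proof of Proposition 5.1.* We work on $\Omega_{j+1}\cap\{\sigma>T\}$. Note that $\sqrt{vT}=N^{3\varepsilon/2}\delta$.

By Doob's inequality, $\mathbb P(\sup|\mathsf M|\ge\bar\delta/2)\le CN^{-\varepsilon}$. Off this event, (6.7) shows that $\varsigma=T$ and $\sup_{t\le T}|h_t|<\bar\delta=N^\varepsilon\delta_j$. This is the upper bound required in $\Omega_j$.

For the lower bound, put $V=v(T-t_{j+1})\ge vT/2$. By the Dambis–Dubins–Schwarz theorem, on an extension of the space we have $\mathsf M=\mathsf b(\langle\mathsf M\rangle)$, where $\mathsf b$ is a Brownian motion independent of $\mathcal F_{t_{j+1}}$.

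By Lemma 6.3, $|\langle\mathsf M\rangle_T-V|\le N^{-\varepsilon/2}V$ off a further event of probability $CN^{-\varepsilon/2}$. Doob's inequality for $\mathsf b$ then gives $|\mathsf M_T-\mathsf b(V)|\le N^{-\varepsilon/8}\sqrt V$ off an event of probability $CN^{-\varepsilon/4}$.

We have $\delta_j+\rho^2\le CN^{-\varepsilon/2}\sqrt V$. So, outside the discarded events, the inequality $|h_T\cdot\mathbf e_j|<\delta_j$ forces
$$|h_{t_{j+1}}\cdot\mathbf e_j+\mathsf b(V)|\le2N^{-\varepsilon/8}\sqrt V.$$
Here $\mathsf b(V)$ is Gaussian with variance $V$ and is independent of $h_{t_{j+1}}$. The last event therefore has probability at most $CN^{-\varepsilon/8}$. ∎

## 7. Applications

### 7.1. Navier–Stokes equations: proof of Theorem 1.3(i)

Take $H=\mathbb H^s$, $A=-I-\Lambda$ and $F(u)=u-\Pi\operatorname{div}(u\otimes u)$. Then $H_r=\mathbb H^{s+2\theta r}$. For $\alpha<s+\theta-d/2$ we have $\sum_k\langle k\rangle^{2(\alpha-s-\theta)}<\infty$, with room in the exponent. By Kolmogorov's criterion, the stochastic convolution is continuous in $\mathbb H^\alpha$ and in $\mathbb H^{\alpha,4}$.

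In the first case, the interval for $\alpha$ is nonempty precisely because $\theta>(d+2)/6$. We have $d/2<\alpha<s$. So (H2) holds with $a=0$, and $F$ is a continuous quadratic polynomial from $\mathbb H^\alpha$ to $\mathbb H^{\alpha-1}$. This is (H3) with
$$\beta=\frac{s+1-\alpha}{2\theta}<1.$$

In the second case, use the fractional Leibniz rule [10],
$$\|u\otimes v\|_{H^\alpha}\le C\|u\|_{H^{\alpha,4}}\|v\|_{H^{\alpha,4}}.$$
It shows that $F$ maps $E$ smoothly to $\mathbb H^{\alpha-1}$, so $\beta=(s+1-\alpha)/2<1$. The embedding $\mathbb H^{\alpha+d/4}\subset\mathbb H^{\alpha,4}$ gives (H2) with $a=\frac12\max(0,\alpha+d/4-s)<\frac12$. Finally,
$$a+\beta=\max\big(\beta,(4+d)/8\big)<1.$$
In both cases Theorem 1.2 applies. ∎

**Remark 7.1.** If $B$ is bounded, the Girsanov densities of the truncated equations are bounded in $L^2$, uniformly in $R$. So if the solution with $B=0$ does not explode, neither does the solution of (1.1).

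### 7.2. Reaction–diffusion equations

Let $H=L^2(0,1)$, let $A$ be the Dirichlet Laplacian, and let $F(x)=-(m+1)|x|^{m-1}x$ with $m\ge1$. This is the main example of [7]. Hypotheses (H1)–(H3) hold with $E=L^{2m}(0,1)$, $a=\frac14$ and $\beta=0$. So, for every bounded Borel $B$, pathwise uniqueness holds from every initial condition in $L^{2m}$.

Similarly, let $F=0$ and $E=H$, and let $A^{-1}$ be of trace class. The stochastic convolution is then continuous in $H$ by [15, Lemma 2.1]. Hence the uniqueness theorem of [6] holds with no exceptional set of initial conditions.
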